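\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Sph}{\mathbb{S}^0}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ob}{\bar{\mathcal{O}}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\wt}[1]{\langle #1\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spa}{Spa}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

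\begin{document}

\title[Homotopy fixed points and the growth of chromatic homotopy groups]{Continuous homotopy fixed points of Lubin--Tate spectra and the growth of chromatic homotopy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E_n$ be the Lubin--Tate spectrum and $G_n$ the extended Morava stabilizer group, so that $E_n^{hG_n}$ is the $K(n)$-local sphere. For every height $n$ and every prime $p$, we prove that $\pi_t(E_n^{hG_n})$ is generated over $\Z_p$ by $O((\log|t|)^{n-1})$ elements. The same bound holds for the ranks of the homotopy groups of the $E(n)$-local sphere. It is the true average order of growth for the $E(n)$-local sphere at all primes, and for the $K(n)$-local sphere at large primes. We also show that the $s$-line of the Adams--Novikov $E_2$-term has rank $O((\log t)^{s-1})$ in internal degree $t$, and that this is again the true average order. The proof does not assume that the homotopy groups are finitely generated.
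\end{abstract}
\maketitle

\section{Introduction}

When a profinite group acts continuously on a spectrum, the homotopy groups of the homotopy fixed points are approached through continuous cohomology. The example that drives the theory is the action of $G_n=S_n\rtimes\mathrm{Gal}(\F_{p^n}/\F_p)$ on the Lubin--Tate spectrum $E_n$, for which $E_n^{hG_n}\simeq L_{K(n)}\Sph$ by Devinatz and Hopkins \cite{DH}. Davis and Quick \cite{DQ} compared the profinite and discrete models of these fixed points and showed that they can be formed in stages. One of their motivations was the work of Devinatz \cite{Dev} on the conjecture that each $\pi_tL_{K(n)}\Sph$ is a finitely generated $\Z_p$-module. A proof of that conjecture has recently appeared in the preprint \cite{OAI1}. The purpose of this paper is to answer the next question, which is how large the groups are.

\subsection{The size of the homotopy groups of $E_n^{hG_n}$}
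Fix a prime $p$ and a height $n\ge1$, and let $L_n$ denote $E(n)$-localization. If a $\Z_p$-module is a finite direct sum of nonzero cyclic modules and copies of $\Q_p/\Z_p$, we call the number of summands its \emph{rank}. For a finitely generated module, this is the minimal number of generators. Put
\[\ell(t)=\log(|t|+2).\]
Implied constants may depend on everything except $t$ and $T$.

\begin{theorem}\label{main}
For every $t\in\Z$, the $\Z_p$-module $\pi_tL_{K(n)}\Sph$ is finitely generated, and
\[\rank\pi_tL_{K(n)}\Sph=O\bigl(\ell(t)^{n-1}\bigr).\]
For $t\neq0$ we also have $\rank\pi_tL_n\Sph=O(\ell(t)^{n-1})$.
\end{theorem}

In particular, the quotient of the $t$th stable stem that is detected by $L_n\Sph$ has rank at most a constant times $(\log t)^{n-1}$. The next result shows that the exponent in Theorem \ref{main} is the right one.

\begin{theorem}\label{sharp}
As $T\to\infty$,
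\[\frac1T\sum_{0<t\le T}\rank\pi_tL_n\Sph\asymp(\log T)^{n-1}.\]
If $p$ is odd and $2p-2>n^2$, the same is true for $L_{K(n)}\Sph$.
\end{theorem}

We do not prove the lower bound for $L_{K(n)}\Sph$ at the remaining primes, and we do not make the constants explicit. The upper bounds come from the following theorem on continuous cohomology, in which $\det\colon S_n\to\Z_p^\times$ is the reduced norm.

\begin{theorem}\label{cohom}
Fix $s\ge0$ and $j\in\Z$. Then both
\[H^s_c\bigl(S_n;\pi_tE_n/p\otimes{\det}^j\bigr)\quad\text{and}\quad H^s_c\bigl(S_n;\pi_tE_n/(p,u_1^\infty,\dots,u_{n-1}^\infty)\bigr)\]
have finite dimension $O(\ell(t)^{n-1})$.
\end{theorem}

\subsection{An application: the lines of the Adams--Novikov $E_2$-term}
The second family of groups in Theorem \ref{cohom} is the input to the chromatic spectral sequence. Letting $n$ vary, we obtain a statement that involves no localization.

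\begin{theorem}\label{anss}
For every prime $p$ and every $s\ge1$,
\[\rank\Ext^{s,t}_{BP_*BP}(BP_*,BP_*)=O\bigl(\ell(t)^{s-1}\bigr),\]
and the average of this rank over $0<t\le T$ is $\asymp(\log T)^{s-1}$.
\end{theorem}

The proofs of these four theorems are completed in Section \ref{LT}.

\subsection{Earlier work}
At height one, Theorem \ref{main} is classical. At height two and $p\ge5$, the groups were computed by Shimomura and Yabe \cite{SY} (see also \cite{Beh}), and the lines $s\le2$ in Theorem \ref{anss} are known explicitly (see \cite{MRW} and \cite[Chapter 5]{Rav}). The finiteness question is discussed by Hovey and Strickland \cite{HS}. Growth rates in stable homotopy theory, including those of the chromatic layers, are the subject of Burklund's paper \cite{Bur}. We know of no earlier polylogarithmic bound for $n\ge3$. If one only knows that the groups in Theorem \ref{cohom} are finite, then the exact sequences for multiplication by $v_1,\dots,v_{n-1}$ give the much weaker bound $O(|t|^{n-1})$.

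The idea of studying the cohomology of $S_n$ through the isomorphism between the Lubin--Tate and Drinfeld towers is due to Barthel, Schlank, Stapleton and Weinstein \cite{BSSW}, who used it to compute $\pi_*L_{K(n)}\Sph\otimes\Q$. Versions in characteristic $p$, on individual height strata, are developed in \cite{BMR} and \cite{OAI2}; the latter also uses compact supports and a resolution by rational flags. We borrow that resolution from Orlik \cite{Orl}, and the method of nested coverings from Scholze \cite{Sch}. The relation between Newton polygons and the building in Section \ref{four} goes back to Fargues \cite{Far}. The classes used for our lower bounds are the divided Greek letter elements of \cite{MRW}, and we realize them by the argument of Hopkins and Smith \cite{HoS}. No result of \cite{OAI1,OAI2,BMR} is used.

\subsection{Why the exponent is $n-1$, and why small primes cause no trouble}
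The proof of Theorem \ref{cohom} has two parts. Section \ref{three} reduces it to an estimate for $\OO^+/p$-cohomology on the generic fiber of Lubin--Tate space. A direct comparison loses a factor $(\zeta_p-1)^{n-1}$, which is zero modulo $p$ once $n\ge p$. We avoid this loss by an induction on the cohomological degree, carried out for all Frobenius twists at once.

By the isomorphism of towers, the generic fiber modulo $S_n$ is an open substack of $[\PP^{n-1}/\GL_n(\Z_p)]$. The line bundle $\omega$ associated to $\pi_2E_n$ extends over the whole of this stack. In Section \ref{four} we cover the stack by pieces indexed by the vertices of a Weyl chamber within distance about $\log|t|$ of the origin. There are $O(\ell(t)^{n-1})$ such vertices. By cutting the base $p$ expansion of $t$ into blocks and using one Hasse invariant for each block, we show that every piece makes a bounded contribution to the cohomology of $\omega^t$.

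\section{Modules and sheaves over $\OO_C$}

From now on $d=n-1$, $S=S_n$ and $\F=\F_{p^n}$, and all group cohomology is continuous. Let $C$ be an algebraically closed, spherically complete extension of $W(\F)[1/p]$ whose valuation $v$ has value group $\mathbb{R}$ and satisfies $v(p)=1$. Choose elements $p^r\in C$ of valuation $r$, multiplicatively in $r\in\mathbb{R}$. The word ``almost'' refers to the maximal ideal of $\OO_C$. The ring $\OO_C/p$ is almost self-injective.

\subsection{Approximate ranks}

\begin{defn}
For an $\OO_C$-module $M$ and $\epsilon\ge0$, let $\rk_\epsilon M$ be the supremum of the minimal numbers of generators of the finitely generated submodules of $p^\epsilon M$. A family of modules $(M_t)_{t\in\Z}$ is \emph{small} if $\rk_\epsilon M_t=O(\ell(t)^d)$ for each fixed $\epsilon>0$.
\end{defn}

Passing to a subquotient does not increase $\rk_\epsilon$. Since $\OO_C$ is a valuation ring, a module with $N$ generators has $\rk_0\le N$.

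\begin{lemma}\label{rank}
\begin{enumerate}
\item[(a)] If $M'\to M\to M''$ is exact, then $\rk_{\epsilon'+\epsilon''}M\le\rk_{\epsilon'}M'+\rk_{\epsilon''}M''$. Also, $\rk_\epsilon\bigoplus M_i\le\sum\rk_\epsilon M_i$.
\item[(b)] If $pM=0$ and $\eta>0$, then $\rk_{\epsilon+\eta}\Hom(M,\OO_C/p)\le\rk_\epsilon M$.
\item[(c)] Let $E_{(b+1)}\to\dots\to E_{(0)}$ be maps of first quadrant spectral sequences, with abutments $H_{(m)}^*$. Suppose that on some page, in each bidegree of total degree $b$, the image of each map has $\rk_\epsilon\le N$. Then the image of $H^b_{(b+1)}\to H^b_{(0)}$ has $\rk_{(b+1)\epsilon}\le(b+1)N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take finitely many $m_i\in M$. By Nakayama's lemma, after an invertible change of the $m_i$, all but $\rk_{\epsilon''}M''$ of the elements $p^{\epsilon''}m_i$ map to zero in $M''$. These come from $M'$, and the first claim follows. For the second, apply the first to $\bigoplus p^\epsilon M_i$ with $\epsilon'=\epsilon''=0$.

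(b) Given functionals $\phi_1,\dots,\phi_N$, let $\tilde M\subset\OO_C^N$ be the preimage of the image of $M$ in $(\OO_C/p)^N$. A lattice $M_0$ with $p\OO_C^N\subset M_0\subset\tilde M$ and of nearly minimal colength contains $p^\eta\tilde M$. After a change of basis, $M_0=\bigoplus p^{a_i}\OO_C$. At most $\rk_\epsilon M$ of the $a_i$ are less than $1-\epsilon$, and $p^{\epsilon+\eta}\phi_i=0$ for every other $i$.

(c) Let $M_i$ be the image of $F^iH^b_{(b+1-i)}$ in $H^b_{(0)}$. The map $F^iH^b_{(b+1-i)}\to\mathrm{gr}^iH^b_{(b-i)}$ has an image with $\rk_\epsilon\le N$, and its kernel maps into $M_{i+1}$. Since $M_{b+1}=0$, the claim follows from (a).
\end{proof}

Thus small families are closed under subquotients, extensions and almost isomorphisms, and under substitutions $t\mapsto at+b$.

We also note that if $pM=0$ and $\rk_\epsilon M<\infty$ for all $\epsilon>0$, then $M$ is almost finitely generated. Indeed, the finitely generated submodules of $p^\epsilon M$ have bounded normalized length, and one of nearly maximal length contains $p^{2\epsilon}M$.

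\subsection{Weighted line bundles}\label{weights}
We use the v-topology on perfectoid spaces over $C$ \cite{SchD}, and we regard rigid spaces and their quotients by profinite groups as v-stacks. Let $\OO^\circ$ be the sheaf of functions of valuation $\ge0$ at all rank one points. It is almost equal to $\OO^+$. A bar denotes reduction modulo $p$, and $\Ob=\OO^\circ/p$.

A \emph{product of points} is a space $\Spa(R,R^+)$ with $R^+=\prod C_i^+$ and $R=R^+[1/p]$, where the $(C_i,C_i^+)$ are complete algebraically closed affinoid fields over $C$. In this case $R^\circ=\prod\OO_{C_i}$. Products of points form a basis of the topology.

Let $\mathcal L$ be a line bundle over $\OO^\circ$ and $f$ a continuous real-valued function. We write $\mathcal L\wt f\subset\mathcal L[1/p]$ for the sheaf of sections of valuation $\ge f$. It is again a line bundle, as one sees on products of points. Adding a constant to $f$ does not change its isomorphism class. If $|f-f'|\le\eta$, then multiplication by $p^\eta$ gives maps
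\begin{equation}\label{near}
\bar{\mathcal L}\wt f\rightleftarrows\bar{\mathcal L}\wt{f'}\quad\text{whose composites are }p^{2\eta}.
\end{equation}

For $Y=\Spa(R,R^+)$ affinoid perfectoid, $R\Gamma(Y,\Ob)$ is almost $R^\circ/p$ \cite[Proposition 8.8]{SchD}. Let $Z$ be a quasi-compact quasi-separated diamond over $C$ and $\FF$ a vector bundle over $\Ob$ on $Z$. Using an affinoid perfectoid hypercover that trivializes $\FF$, and the flatness of $R^\circ/p$ over $\OO_C/p$, we get an almost isomorphism
\begin{equation}\label{kunneth}
R\Gamma(Z,\FF)\otimes_{\OO_C/p}R^\circ/p\longrightarrow R\Gamma(Z\times Y,\FF).
\end{equation}
Take $Y$ profinite. It follows that if a profinite group $\Gamma$ acts on $(Z,\FF)$, then, up to almost isomorphism, the $H^j(Z,\FF)$ are discrete $\Gamma$-modules and there is a Hochschild--Serre spectral sequence converging to $H^*([Z/\Gamma],\FF)$.

Let $\Lambda=\Z_p^n$, and let $\PP$ be the $d$-dimensional projective space over $C$ of line quotients of $\Lambda\otimes\OO$. A lattice $\Lambda_0\subset\Lambda[1/p]$ generates an $\OO^\circ$-line bundle $\tau_{\Lambda_0}$ in the tautological quotient. For open subsets of $\PP$, the notation $Z\Subset Z'$ means that $Z'$ contains the closure of $Z$. Put $N_0=\prod_{i=1}^n(p^i-1)$. We identify a $\mu_{N_0}$-torsor with the associated line bundle.

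\begin{lemma}\label{CS}
Let $Z\Subset Z'$ be quasi-compact open subsets of $\PP$. Let $\FF=\bar\tau_{\Lambda_0}^a\wt\phi\otimes\LL$, where $\phi$ is a continuous function and $\LL$ is a $\mu_{N_0}$-torsor on $Z'$. Then the image of $H^b(Z',\FF)\to H^b(Z,\FF)$ is almost finitely generated.
\end{lemma}

\begin{proof}
Scholze \cite[Lemma 5.6]{Sch} proves this for the tensor product of $\OO^+/p$ with an $\F_p$-local system, when $Z'$ is an affinoid with a toric chart and $Z$ is a rational subset. The bundle $\LL$ is a summand of such a tensor product. In general, choose $b+2$ strictly nested finite families of such affinoids in $Z'$, as in \cite[Lemma 5.3]{Sch}, with the smallest family covering $Z$. Take them so small that on each one, $\tau_{\Lambda_0}$ is a weighted trivial bundle and the resulting weight of $\FF$ is within $\eta$ of a constant. Apply \eqref{near} and Lemma \ref{rank}(c) to the \v Cech spectral sequences. The image then has finite $\rk_{3(b+1)\eta}$, and $\eta>0$ was arbitrary.
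\end{proof}

\subsection{The two towers and a $p$-divisible group over $\PP$}\label{towers}
Let $A=\pi_0E_n=W(\F)[[u_1,\dots,u_d]]$, and let $\mm$ be the maximal ideal of $\bar A$. Let $H$ be the universal deformation, viewed as a $p$-divisible group, and let $\omega=\omega_H$ be its module of invariant differentials. Write $\Omega^j$ for the continuous $j$-forms of $\bar A$ over $\F$. There are $S$-equivariant isomorphisms
\begin{equation}\label{KS}
\pi_{2t}E_n\cong\omega^t,\qquad\Omega^1\cong\bar\omega\otimes\bar\omega_{H^\vee},\qquad\Omega^d\cong\bar\omega^n\otimes{\det}^{\pm1}.
\end{equation}
The second is the Kodaira--Spencer isomorphism. For the third, where the sign depends on conventions, see \cite{HG}.

Let $X$ be the generic fiber of $\mathrm{Spf}\,A$ over $C$, an open ball. Let $\mathcal D\subset\PP$ be Drinfeld's space, the locus on which no nonzero element of $\Lambda$ vanishes. Put $K=\GL(\Lambda)$ and $K'=1+p^2\mathrm{End}(\Lambda)$. We use two theorems of Scholze and Weinstein, the second of which goes back to Faltings and Fargues.

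\begin{itemize}
\item[(i)] \cite[Theorem B]{SW}. For $C'$ complete and algebraically closed, $p$-divisible groups $H$ over $\OO_{C'}$ are equivalent to pairs consisting of a finite free $\Z_p$-module and a quotient of its base change to $C'$. The pair attached to $H$ is $\Hom(H,\mu_{p^\infty})$ with the Hodge--Tate map $y\mapsto y^*(dT/T)\in\omega_H[1/p]$.
\item[(ii)] \cite[Theorem 7.2.3]{SW}; see also \cite[Theorem 3.9.1]{BSSW}. Sending a deformation to its pair defines an isomorphism $\XX:=[X/S]\cong[\mathcal D/K]$.
\end{itemize}

We extend $H$ from $\XX$ to $[\PP/K]$ as follows. Given a product of points over $\PP$, (i) gives $p$-divisible groups $H_i$ over the rings $\OO_{C_i}$, of height $n$ and dimension one. Their product is a $p$-divisible group over $R^\circ$, with an identification of $\Lambda$ with the Tate module of its dual. Its Hodge--Tate map is the given quotient of $\Lambda\otimes R$, because this is so in each factor. By the full faithfulness in (i), its fiber at any geometric point is canonically the group attached to that point. A $p$-divisible group over $\prod\OO_{C_i}$ is the product of its restrictions to the factors, so the construction commutes with maps between products of points. It is also $K$-equivariant.

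Hence $\omega$ and $\omega_{H^\vee}$ extend to vector bundles over $\OO^\circ$ on $[\PP/K]$, and $\omega[1/p]$ is the tautological quotient.

\section{Comparing continuous cohomology with the generic fiber}\label{three}

Let $F$ denote the absolute Frobenius. Let $\mathcal A$ be the class of finite tensor products of the equivariant $\bar A$-modules $F^{e*}\Omega^j$, for $e,j\ge0$. For $V\in\mathcal A$, put $V_t=\bar\omega^t\otimes V$. In this section we prove the following result.

\begin{theorem}\label{compare}
Suppose that the family $H^s(\XX,V_t\otimes_{\bar A}\Ob)$ is small for all $s$ and all $V\in\mathcal A$. Then $\dim H^s(S;V_t)=O(\ell(t)^d)$ for all $s$ and all $V\in\mathcal A$.
\end{theorem}

\subsection{Recollections on prismatic cohomology}
Let $R$ be a $p$-completely smooth $\OO_C$-algebra of relative dimension $d$, and let $\xi$ generate the kernel of $A_{\inf}\to\OO_C$. Let $D(R)$ be the prismatic cohomology of $R$ over $A_{\inf}$, reduced modulo $p$, and let $\varphi$ be its Frobenius. All quotients of $D(R)$ are derived. The Hodge--Tate comparison \cite[Theorem 6.3]{BS} says that $D(R)/\xi$ is naturally an $\bar R$-algebra with $H^j=\Omega^j_{\bar R}$.

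Put $D_e(R)=D(R)/\xi^{p^e}$, and make it an $\bar R$-algebra through $\varphi^e\colon D(R)/\xi\to D(R)/\xi^{p^e}$. Evaluating on perfectoid $R$-algebras and applying $\varphi^{-e}$ gives a natural $\bar R$-linear map
\begin{equation}\label{perf}
D_e(R)\longrightarrow R\Gamma(\Spa(R[1/p],R),\Ob).
\end{equation}
By \cite[Theorem 17.2]{BS}, this is almost the reduction modulo $(p,\xi)$ of the map
\[L\eta_{\varphi^{-e-1}(\mu)}R\nu_*\mathbb A_{\inf}\to R\nu_*\mathbb A_{\inf},\]
in the notation of \cite{BMS}. The latter has an inverse up to $\varphi^{-e-1}(\mu)^d$ \cite[Lemma 6.9]{BMS}. Hence the cone of \eqref{perf} lies almost in degrees $[-1,d]$, and its cohomology is killed by $p^{\epsilon_e}$, where $\epsilon_e$ is independent of $R$ and tends to $0$.

Let $Q_e(R)$ be the cone of $\bar R\to D_e(R)$, and put $c=p^{-e}$. The filtration of $\OO_C/p$ by the powers of $p^c$ induces a finite filtration of $Q_e(R)$, each graded piece of which is the cone of $\bar R/p^c\to D(R)/\xi$. On $H^0$ this map is $F^e$, which is injective. So $Q_e(R)$ has a natural finite $\bar R$-linear filtration whose graded pieces are
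\begin{equation}\label{pieces}
\mathrm{coker}\bigl(F^e\colon\bar R/p^c\to F^e_*\bar R\bigr)\qquad\text{and}\qquad F^e_*\Omega^j_{\bar R}[-j]\quad(1\le j\le d).
\end{equation}
What matters is that all of these lie in degrees $\ge0$.

\subsection{Passing to the open ball}
The ball $X$ is the union of the $S$-stable closed balls with models $R_N=\OO_C\langle u_1/p^{1/N},\dots,u_d/p^{1/N}\rangle$. The statements above also apply to the rings of continuous maps $\mathrm{Map}_c(S^m,R_N)$, which are completed filtered colimits of finite products of copies of $R_N$. For a complex $\mathcal G(R)$ of $\bar R$-modules that is natural in $R$, and a finite free equivariant $\bar A$-module $V$, define
\[\HH(V,\mathcal G)=R\!\lim_N\mathrm{Tot}\bigl(V\otimes_{\bar A}\mathcal G(\mathrm{Map}_c(S^\bullet,R_N))\bigr).\]
This is exact in $\mathcal G$. When $\mathcal G$ is the target of \eqref{perf}, it is $R\Gamma(\XX,V\otimes\Ob)$.

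For a finitely generated equivariant $\bar A$-module $M$ and $0<c\le1$, put
\[\mathcal C_c(M)=R\!\lim_N\bigl(R\Gamma(S;M/\mm^N)\otimes_\F\OO_C/p^c\bigr).\]
This is exact in $M$. The groups $H^a(S;M/\mm^N)$ are finite, so $H^a\mathcal C_c(M)$ is a product of copies of $\OO_C/p^c$. Thus
\begin{equation}\label{dim}
\rk_\epsilon H^a\mathcal C_c(M)=\dim H^a(S;M)\qquad(0\le\epsilon<c),
\end{equation}
where both sides may be infinite.

\begin{lemma}\label{ball}
The following natural maps are almost isomorphisms:
\[\mathcal C_c(V)\to\HH(V,\bar R/p^c),\qquad\mathcal C_{p^{-e}}(V\otimes F^e_*\Omega^j)\to\HH(V,F^e_*\Omega^j_{\bar R}).\]
\end{lemma}

\begin{proof}
Consider the equivariant map of towers $(\Omega^j/\mm^N)\otimes\OO_C/p^c\to\Omega^j_{R_N}/p^c$. In the monomial bases it is diagonal, with entry $p^{(i+j)/N}$ on forms whose coefficient has degree $i$. It follows that for $N'\ge2N$, the transition maps from level $N'$ to level $N$ on its kernels and cokernels are killed by $p^{(2N+d)/N'}$.

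So for each $\epsilon>0$, multiplication by $p^\epsilon$ is pro-zero on the towers of kernels and cokernels. This remains true after applying $F^e_*$, tensoring with $V$ and taking $S$-cohomology. Hence the corresponding $\lim$ and $\lim^1$ are almost zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}]
We use induction on $s$. Say that an equivariant module $M$ is \emph{good in degree $a$} if $\dim H^a(S;V_t\otimes M)=O(\ell(t)^d)$ for every $V\in\mathcal A$. The inductive hypothesis is that $\bar A$, and hence each $\Omega^j$, is good in all degrees $a<s$. Since $V_t\otimes F_*M\cong F_*((F^*V)_{pt}\otimes M)$, goodness is preserved by $F_*$.

Let $B^j\subset Z^j\subset F_*\Omega^j$ be the modules of exact and closed forms. The Cartier isomorphism gives exact sequences
\[0\to B^j\to Z^j\to\Omega^j\to0,\qquad0\to Z^j\to F_*\Omega^j\to B^{j+1}\to0.\]
By descending induction on $j$, starting from $B^{d+1}=0$, all the $Z^j$ and $B^j$ are good in degrees $a<s$. The module $F^e_*\bar A/\bar A$ is filtered by the modules $F^i_*B^1$, so it too is good in these degrees. By \eqref{pieces}, \eqref{dim} and Lemma \ref{ball}, the family $H^{s-1}\HH(V_t,Q_e)$ is therefore small for every $e$.

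Choose $e$ so large that the cohomology of the cone of $\HH(V_t,D_e)\to R\Gamma(\XX,V_t\otimes\Ob)$ is killed by $p^{1/4}$ for all $t$. The hypothesis of the theorem then gives $\rk_{1/2}H^s\HH(V_t,D_e)=O(\ell(t)^d)$. In the exact sequence
\[H^{s-1}\HH(V_t,Q_e)\to H^s\HH(V_t,\bar R)\to H^s\HH(V_t,D_e),\]
the middle term thus has $\rk_{3/4}=O(\ell(t)^d)$. By Lemma \ref{ball} and \eqref{dim},
\[\dim H^s(S;V_t)=\rk_{7/8}H^s\mathcal C_1(V_t)=O(\ell(t)^d).\qedhere\]
\end{proof}

\section{Powers of the Hodge bundle on projective space}\label{four}

In this section we verify the hypothesis of Theorem \ref{compare}.

\subsection{Valuations of torsion points and Hasse invariants}
A rank one point $z$ of $\PP$ defines an additive seminorm $v_z(y)=v(y(z))$ on $\Lambda[1/p]$, up to an additive constant. We normalize it so that its minimum on $\Lambda$ is $0$. There is a basis $y_1,\dots,y_n$ of $\Lambda$ such that
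\[v_z\Bigl(\sum a_iy_i\Bigr)=\min_i\,(v(a_i)+s_i),\qquad0=s_1\le\dots\le s_n\le\infty.\]
Put $s_{n+1}=\infty$. For $x\ge0$, the Haar measure of $\{y\in\Lambda:v_z(y)\ge x\}$ is
\[m(x)=\prod_{i=1}^np^{-\max(0,\lceil x-s_i\rceil)}.\]
We have $p^{-n}m(x)\le m(x+1)\le p^{-1}m(x)$. Define
\[\lambda_i=\int_{s_i}^\infty m(x)\,dx,\qquad w_i=\sum_{i<l\le n}(p^l-p^{l-1})\lambda_l.\]
Integrals over lattices are taken with respect to Haar probability measure. For a torsion point $P$ of the group $H$ at $z$, let $v(P)$ be the valuation of its formal coordinate if $P$ lies in the connected part, and $0$ otherwise. The degree of a finite flat subgroup $N$ is $\deg N=\sum_{0\ne P\in N}v(P)$.

\begin{lemma}\label{jensen}
\begin{enumerate}
\item[(a)] For every lattice $\Lambda_0$, we have $\omega=\tau_{\Lambda_0}\wt\psi$, where $\psi(z)=\int_\Lambda v_z-\min_{\Lambda_0}v_z-\frac1{p-1}$.
\item[(b)] If $\Lambda_N\subset\Lambda$ is the annihilator of $N\subset H[p]$, then $\deg N=\int_{\Lambda_N}v_z-\int_\Lambda v_z$.
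\item[(c)] The valuations of the nonzero points of $H[p]$ are the numbers $\lambda_i$, with multiplicities $p^i-p^{i-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element $y\in\Lambda$ with $v_z(y)<\infty$ restricts to a nonzero homomorphism $y(T)$ from the formal group of $H$ to $\hat{\mathbb G}_m$. Its image in $\omega$ is $y'(0)dT$. The zeros of $y(T)$ are simple, and taking logarithms shows that they are torsion points. The infimum of the valuations of its coefficients is $0$, since it takes values $\zeta-1$ for roots of unity $\zeta$ of arbitrarily large $p$-power order. Its Newton polygon therefore gives
\[v(y'(0))=\sum_{0\ne P\in\ker y}v(P).\]
A point of order $p^k$ lies in $\ker y$ with probability $p^{-k}$, and the valuations of the points of order exactly $p^k$ sum to $1$. Hence $\int_\Lambda v(y'(0))\,dy=1/(p-1)$. This is (a).

The lattice $\omega_{H/N}\subset\omega_H$ has colength $\deg N$, so (b) follows from (a) for $H$ and for $H/N$.

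For (c), let $N$ be generated by $P$, and let $i$ be the largest index such that $y_i$ is nontrivial on $P$. The subgroup $\{v_z\ge x\}$ of $\Lambda$ lies in $\Lambda_N$ exactly when $x>s_i$. So the measure of $\{v_z\ge x\}$ in $\Lambda_N$ is $pm(x)$ for $x>s_i$, and $m(x)$ otherwise. By (b), $(p-1)v(P)=(p-1)\lambda_i$.
\end{proof}

The functions $\psi$, $\deg N$ and $\lambda_i$ are continuous; this follows from the uniform approximations in Section \ref{trunc}. Let $\Phi$ be the $\Q$-span of the constant functions and the functions $\int_{\Lambda'}v_z-\int_\Lambda v_z$, where $p\Lambda\subset\Lambda'\subset\Lambda$. The elements of $\Phi$ are $K'$-invariant.

\begin{lemma}\label{devissage}
For $V\in\mathcal A$, the bundle $V\otimes\Ob$ on $[\mathcal D/K']$ lies in the thick subcategory generated by the line bundles $\bar\omega^a\wt f$, with $a\in\Z$ and $f\in\Phi$.
\end{lemma}

\begin{proof}
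This subcategory is closed under tensor products and $LF^*$. So by \eqref{KS} it suffices to treat $\bigwedge^j\bar\omega_{H^\vee}$.

A basis of $\Lambda/p$ gives a $K'$-invariant filtration of $H^\vee[p]$ by finite flat subgroups. Its graded pieces $N_i$ have order $p$, and each comes with a generator of its generic fiber. By Lemma \ref{jensen}(b) and Cartier duality, $f_i=\deg N_i/(p-1)$ lies in $\Phi$. By Tate and Oort \cite{TO}, $N_i$ is locally $\mathrm{Spec}\,\OO^\circ[x]/(x^p-ax)$ with $v(a)=\deg N_i$, and the line spanned by $x$ is canonical. Evaluation at the generator identifies this line with $\OO^\circ\wt{f_i}$. Hence $\omega_{N_i}=\OO^\circ\wt{f_i}/\OO^\circ\wt{pf_i}$.

The sheaves $\omega_{N_i}$ are the graded pieces of a filtration of $\omega_{H^\vee[p]}=\bar\omega_{H^\vee}$. It follows that
\[\bar\omega_{H^\vee}\oplus\bar\omega_{H^\vee}[1]\simeq\bar\omega_{H^\vee}\otimes^L_{\OO^\circ}\Ob\]
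is an iterated extension of the two-term complexes $\Ob\wt{pf_i}\to\Ob\wt{f_i}$. Its $j$th derived exterior power has $\bigwedge^j\bar\omega_{H^\vee}$ as a retract, and is filtered by tensor products of derived exterior powers of these complexes \cite[I.4.3, V.4]{Ill}. For $a\ge1$, the $a$th derived exterior power of a complex of line bundles $\mathcal L'\to\mathcal L$ is a shift of $\mathcal L'^a\to\mathcal L'^{a-1}\otimes\mathcal L$. This proves the lemma.
\end{proof}

\begin{lemma}\label{hasse}
Let $1\le i\le n$ and $e\ge0$. On any open substack of $[\PP/\Gamma]$, with $\Gamma\subset K$ open, on which $s_i<s_{i+1}$ and $\lambda_i\ge p^{-e}$, there is a $\mu_{p^i-1}$-torsor $\LL$ with
\[\bar\omega^{p^e}\cong\LL\otimes\Ob\wt{-p^ew_i/(p^i-1)}.\]
\end{lemma}

\begin{proof}
Locally choose a coordinate $T$ on the formal group of $H$. Let $h\in\omega^{p^i-1}$ be the coefficient of $T^{p^i}$ in $[p](T)$, multiplied by $(dT)^{p^i-1}$. Since $\lambda_i>\lambda_{i+1}$ (where $\lambda_{n+1}=0$), Lemma \ref{jensen}(c) shows that the Newton polygon of $[p](T)$ has a vertex at $p^i$. So $h$ has valuation $w_i$, and all lower coefficients have valuation at least $w_i+\lambda_i$. A change of coordinate alters $h$ by an element of the ideal generated by the lower coefficients.

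Locally choose a $(p^i-1)$th root of $h$. It generates $\omega\wt{w_i/(p^i-1)}$, and any two such generators differ by an element of $\mu_{p^i-1}\cdot(1+p^{p^{-e}}\OO^\circ)$. Modulo $p$, their $p^e$th powers therefore differ by an element of $\mu_{p^i-1}$.
\end{proof}

\subsection{Truncated norms and the local form of $\omega^t$}\label{trunc}
Let $\mathcal B$ be the building of additive norms on $\Lambda[1/p]$ modulo constants, with the distance $\max(\alpha-\beta)-\min(\alpha-\beta)$. A lattice $M$ defines a norm $v_M$, and hence a vertex. A closed ball in $\mathcal B$ is compact, contains finitely many vertices, and is fixed pointwise by an open subgroup of $\GL_n(\Q_p)$.

Fix an integer $L\ge1$. Let $\cS$ be the set of lattices $M$ such that $p^j\Lambda\subset M\subset p^{j-L}\Lambda$ for some $j$. It is closed under scaling and finite intersections. By the Cartan decomposition, $K$ has at most $(L+1)^d$ orbits on the vertices of $\cS$. Define
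\[\rho_z=\min(v_z,L+v_\Lambda).\]
On primitive vectors, $\rho_z(y)$ depends only on $y$ modulo $p^L$. So $\rho\colon\PP\to\mathcal B$ is a continuous $K$-equivariant map. The lattice
\[\{\rho_z\ge a\}=\{v_z\ge a\}\cap p^{\lceil a\rceil-L}\Lambda\]
is the largest member of $\cS$ contained in $\{v_z\ge a\}$. In particular,
\begin{equation}\label{minima}
\min\nolimits_{\Lambda_0}\rho_z=\min\nolimits_{\Lambda_0}v_z\qquad(\Lambda_0\in\cS).
\end{equation}
For $\Lambda_0\in\cS$, let $U(\Lambda_0,R)$ be the preimage under $\rho$ of the open ball of radius $R$ about $\Lambda_0$. These sets cover $\PP$ when $R\ge1$.

\begin{lemma}\label{locality}
The set $U(\Lambda_0,R)$ and the restriction of $\rho$ to it depend only on $\Lambda_0$, $R$ and the set of vertices of $\cS$ within distance $R+2$ of $\Lambda_0$.
\end{lemma}

\begin{proof}
If $M\subsetneq M'$ are members of $\cS$, then $M'\cap p^{-1}M$ is a member of $\cS$ that strictly contains $M$. So to decide whether $M$ is the largest member of $\cS$ in $\{v_z\ge a\}$, it suffices to inspect the vertices within distance $1$ of $M$. For a norm $\alpha$, the lattices $\{\alpha\ge a\}$ lie within distance $1$ of $\alpha$. Hence the condition $\rho_z=\alpha$ involves only the vertices of $\cS$ within distance $2$ of $\alpha$.
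\end{proof}

The next result is the main point of the paper. Its constant is independent of $t$, $L$ and $\Lambda_0$.

\begin{prop}\label{localform}
Fix $f\in\Phi$ and $R\ge1$. There is a constant $c$ with the following property. Let $p^L>|t|$ and $\Lambda_0\in\cS$. Then on $[U(\Lambda_0,R)/(K'\cap\GL(\Lambda_0))]$ there is an isomorphism
\[\bar\omega^t\wt f\cong\bar\tau_{\Lambda_0}^a\wt\phi\otimes\LL,\]
where $|a|\le c$, $\LL$ is a $\mu_{N_0}$-torsor, and $\phi$ is within $c(1+|t|)p^{-L}$ of a $c$-Lipschitz function of $\rho_z$.
\end{prop}

\begin{proof}
In this proof, the constants implied by $\ll$, $\gg$ and $\asymp$ depend only on $n,p,f$ and $R$.

We begin by approximating the functions of the previous subsection. We have
\[0\le\int_\Lambda(v_z-\rho_z)\le\int_L^\infty m(x)\,dx\le p^{-L}.\]
Together with \eqref{minima}, this shows that replacing $v_z$ by $\rho_z$ changes $\psi$ and $f$ by $\ll p^{-L}$. The resulting functions of $\rho_z$ have Lipschitz constants $\ll1$.

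The numbers $\sigma_i=\min(s_i,L)$ are the successive minima of $\rho_z$ relative to $\Lambda$, so they are $1$-Lipschitz functions of $\rho_z$. The integral $\lambda_l'=\int_{\sigma_l}^Lm(x)\,dx$ depends only on $\sigma=(\sigma_i)$, and $|\lambda_l-\lambda'_l|\le p^{-L}$. Let $\sigma^0$ and $m^0$ be the data attached in the same way to the norm $v_{\Lambda_0}$, and put $m_i=m^0(\sigma_i^0)$. On $U(\Lambda_0,R)$ we have $|\sigma_i-\sigma_i^0|<R$, and hence $m\asymp m^0$ on $[0,L]$.

If $\sigma$ moves by $\delta$, then $m$ changes only on a set that meets each unit interval in measure at most $n\delta$. Since $m^0$ decays geometrically, we conclude that
\begin{equation}\label{lip}
\lambda_l'\text{ has Lipschitz constant}\ll m_l\text{ on }\rho(U(\Lambda_0,R)).
\end{equation}

Put $\sigma^0_{n+1}=L$, and let $i_1<\dots<i_r$ be the indices $i\le n$ with $\sigma^0_{i+1}-\sigma^0_i>2R$. If there are none, then $L$ and $t$ are bounded, and the proposition follows from Lemma \ref{jensen}(a). So assume that $r\ge1$. For $i=i_\nu$, we have $s_i<s_{i+1}$ and $\lambda_i\gg m_i$ throughout $U(\Lambda_0,R)$. We can therefore choose integers $0\le e_1\le\dots\le e_r$ with $p^{e_\nu}\asymp m_{i_\nu}^{-1}$, such that Lemma \ref{hasse} applies to each pair $(i_\nu,e_\nu)$. Since all the other gaps of $\sigma^0$ are bounded,
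\[m_{i_1}\asymp1,\qquad m_{i_\nu+1}\asymp m_{i_{\nu+1}}\quad(\nu<r),\qquad m_{i_r+1}\ll p^{-L}\quad(\text{if }i_r<n).\]

Now cut the base $p$ expansion of $|t|$ at the places $e_1,\dots,e_r$. This gives
\[t=t_0+t_1+\dots+t_r,\]
where $|t_\nu|\le|t|$ for all $\nu$, $p^{e_\nu}$ divides $t_\nu$ for $\nu\ge1$, and $|t_\nu|<p^{e_{\nu+1}}$ for $\nu<r$. The estimates above show that
\begin{equation}\label{blocks}
|t_0|\ll1,\qquad|t_\nu|\,m_l\ll1\quad(\nu\ge1,\ i_\nu<l\le n).
\end{equation}
Apply Lemma \ref{jensen}(a) to $\bar\omega^{t_0}$, and Lemma \ref{hasse} to each of the other factors $\bar\omega^{t_\nu}$. We obtain the required isomorphism, with $a=t_0$ and
\[\phi=f+t_0\psi-\sum_{\nu=1}^r\frac{t_\nu w_{i_\nu}}{p^{i_\nu}-1}.\]
The approximations above change $\phi$ by $\ll(1+|t|)p^{-L}$. Since $w_{i_\nu}$ involves only the $\lambda_l$ with $l>i_\nu$, the approximating function has Lipschitz constant $\ll1$, by \eqref{lip} and \eqref{blocks}.
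\end{proof}

\subsection{The bound on projective space}

\begin{theorem}\label{proj}
For $f\in\Phi$ and $s\ge0$, the family $H^s([\PP/K'],\bar\omega^t\wt f)$ is small.
\end{theorem}

\begin{proof}
Fix $\epsilon>0$. Put $R=s+2$, $\eta=\epsilon/(5(s+1)^2)$ and $\FF=\bar\omega^t\wt f$. Let $c$ be given by Proposition \ref{localform}. Let $L\ge1$ be the least integer with $p^L>|t|$ and $c(1+|t|)p^{-L}\le\eta$. Then $L=O(\ell(t))$.

For $r=1,\dots,R$, the sets $U(\Lambda_0,r)$ form a $K'$-equivariant cover of $\PP$. Its \v Cech spectral sequence has
\[E_1^{a,b}=\bigoplus H^b([U_r/\Gamma],\FF).\]
Here the sum runs over the $K'$-orbits of tuples $(\Lambda_0,\dots,\Lambda_a)$ of vertices of $\cS$, the group $\Gamma$ is the stabilizer of the tuple, and $U_r=\bigcap_iU(\Lambda_i,r)$. If $U_R$ is nonempty, all the $\Lambda_i$ lie within distance $2R$ of $\Lambda_0$. So only $O(L^d)$ orbits with $a\le s$ contribute. By Lemma \ref{rank}(a) and (c), it suffices to show that for $b\le s$ and $r<R$, the image of
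\[H^b([U_{r+1}/\Gamma],\FF)\to H^b([U_r/\Gamma],\FF)\]
has $\rk_{5(s+1)\eta}$ bounded independently of $t$ and of the tuple.

Use an element of $\GL_n(\Q_p)$ to move $\Lambda_0$ to a fixed lattice. There are then only finitely many possibilities for the tuple together with the set of vertices of $\cS$ within distance $R+2$ of $\Lambda_0$. We may therefore fix these data. By Lemma \ref{locality}, this fixes the sets $U_r$ and the map $\rho$ on them. It also fixes a compact open group $\Gamma_0\supset\Gamma$ for which they are equivariant, namely the stabilizer of the data in $\GL(\Lambda_0)$. Only $\Gamma$ and $\FF$ still vary.

Choose $\Gamma_0$-stable quasi-compact opens
\[U_r\subset Z_0\Subset\dots\Subset Z_{b+1}\subset U_{r+1}.\]
Let $M_\FF$ be the image of one of the maps $H^j(Z_{k+1},\FF)\to H^j(Z_k,\FF)$, with $j\le b$. By Lemma \ref{rank}(c), applied to the Hochschild--Serre spectral sequences, it suffices to bound $\rk_{5\eta}H^i(\Gamma;M_\FF)$ for $i\le b$.

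The group $H^1(Z_{b+1},\mu_{N_0})$ is finite, because $Z_{b+1}$ is smooth and quasi-compact and $N_0$ is prime to $p$ \cite[\S6.1]{Hub}. Choose an open normal pro-$p$ subgroup $\Gamma_1\subset\Gamma_0$ that acts trivially on this group and on the ball of radius $R$ about $\Lambda_0$. For every open $\Delta\subset\Gamma_1$ we have
\[H^1([Z_{b+1}/\Delta],\mu_{N_0})=H^1(Z_{b+1},\mu_{N_0}).\]
So on $[Z_{b+1}/(\Gamma\cap\Gamma_1)]$, the torsor $\LL$ of Proposition \ref{localform} comes from one of finitely many torsors on $[Z_{b+1}/\Gamma_1]$. By the Arzel\`a--Ascoli theorem, the function $\phi$ is, up to a constant, within $2\eta$ of one of finitely many continuous functions of $\rho_z$.

By \eqref{near}, there is thus a finite set of bundles $\mathcal G$ on $[Z_{b+1}/\Gamma_1]$, of the kind in Lemma \ref{CS}, with the following property. For every pair $(\Gamma,\FF)$, some $\mathcal G$ in the set admits $(\Gamma\cap\Gamma_1)$-equivariant maps $\FF\rightleftarrows\mathcal G$ whose composites are $p^{4\eta}$.

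By Lemma \ref{CS}, each of the finitely many modules $p^\eta M_{\mathcal G}$ lies in a finitely generated submodule of a discrete $\Gamma_1$-module. Hence it has finite $\rk_0$, and some uniform subgroup $\Gamma_2\subset\Gamma_1$, open and normal in $\Gamma_0$, acts trivially on all of them. The module $M'=p^{5\eta}M_\FF$ is a subquotient of one of them. So $\rk_0M'$ is bounded, and $\Gamma\cap\Gamma_2$ acts trivially on $M'$.

Every open subgroup of $\Gamma_2$ is $p$-valued of rank $n^2$, so its mod $p$ cohomology has total dimension at most $2^{n^2}$ \cite[V.2.2]{Laz}. The index of $\Gamma\cap\Gamma_2$ in $\Gamma$ is at most $[\Gamma_0:\Gamma_2]$. The Hochschild--Serre spectral sequence for this subgroup now bounds $\rk_0H^i(\Gamma;M')$. Multiplication by $p^{5\eta}$ on $H^i(\Gamma;M_\FF)$ factors through $H^i(\Gamma;M')$, and this completes the proof.
\end{proof}

\subsection{From projective space to Drinfeld's space}
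Write $j\colon\mathcal Y=[\mathcal D/K']\to\mathcal P=[\PP/K']$ for the open immersion.

For a nonempty subset $J\subset\{1,\dots,d\}$, consider the profinite set of chains of subspaces $W_1\subset\dots\subset W_r\subset\Lambda[1/p]$ whose set of dimensions is $J$. Let $\PP_J$ be the space of pairs $(W_\bullet,z)$ such that $W_r$ vanishes at $z$, and let $\pi_J\colon\PP_J\to\PP$ be the projection. Orlik's complex \cite{Orl} is
\[0\to j_!\F_p\to\F_p\to\bigoplus_{|J|=1}\pi_{J*}\F_p\to\bigoplus_{|J|=2}\pi_{J*}\F_p\to\cdots.\]
It is exact. Indeed, its stalk at a point $z\notin\mathcal D$ is the augmented complex of continuous cochains on the poset of nonzero subspaces vanishing at $z$, and this poset has a largest element.

Let $\FF$ be a vector bundle over $\Ob$ on $\mathcal P$. The pullback of $\PP_J$ to a product of points $Y$ is a cofiltered limit of finite disjoint unions of open and closed subspaces of $Y$. So $\pi_{J*}\F_p\otimes\FF$ is almost $R\pi_{J*}\pi_J^*\FF$, and we get an almost resolution
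\begin{equation}\label{orlik}
j_!j^*\FF\to\FF\to\bigoplus_{|J|=1}R\pi_{J*}\pi_J^*\FF\to\cdots\to R\pi_{\{1,\dots,d\}*}\pi_{\{1,\dots,d\}}^*\FF.
\end{equation}

\begin{cor}\label{compact}
For $f\in\Phi$ and all $s$, the family $H^s(\mathcal P,j_!\,\bar\omega^t\wt f)$ is small.
\end{cor}

\begin{proof}
By \eqref{orlik} and Theorem \ref{proj}, it remains to treat the stacks $[\PP_J/K']$. Each is a finite disjoint union of stacks $[\PP''/\Gamma]$. Here $\Gamma$ is the stabilizer of a chain, and $\PP''$ is the projective space attached to $\Lambda''=\Lambda/(\Lambda\cap W_r)$. The group $\Gamma$ maps onto $K''=1+p^2\mathrm{End}(\Lambda'')$.

On $\PP''$, the integral of $v_z$ over a lattice equals its integral over the image of that lattice in $\Lambda''[1/p]$. So by Lemma \ref{jensen}(a), the restriction of $\bar\omega^t\wt f$ is pulled back from a bundle of the same form on $[\PP''/K'']$. The mod $p$ cohomology of $\ker(\Gamma\to K'')$ is finite, and it is filtered by trivial representations of the pro-$p$ group $K''$. The claim follows from the Leray spectral sequence and Theorem \ref{proj} for $\Lambda''$.
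\end{proof}

To pass from compact supports to ordinary cohomology, we need only one half of Poincar\'e duality. It follows from the usual argument with the class of the diagonal.

\begin{lemma}\label{duality}
Let $\FF$ be a vector bundle over $\Ob$ on $\mathcal P$. Then $H^s(\mathcal Y,\FF)$ almost injects into
\[\Hom\bigl(H^{n^2+2d-s}(\mathcal P,j_!\FF^\vee),\OO_C/p\bigr).\]
\end{lemma}

\begin{proof}
We work up to almost isomorphism and trivialize the Tate twists. Let $q\colon\mathcal P\to\mathcal Z=[\Spa C/K']$ be the projection, and let $g=qj$. The primitive comparison theorem \cite[Theorem 5.1]{Sch} and \eqref{kunneth} give the projective bundle formula $Rq_*\Ob=\bigoplus_{i=0}^d\Ob[-2i]$. In particular, there is a trace $\mathrm{tr}\colon Rq_*\Ob\to\Ob[-2d]$.

A class $y\in H^s(\mathcal Y,\FF)$ is adjoint to a map $\tilde y\colon j_!\FF^\vee\to\Ob[s]$. Put
\[\theta(y)=\mathrm{tr}\circ Rq_*\tilde y\colon Rq_*j_!\FF^\vee\to\Ob[s-2d].\]

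We claim that $\theta$ is injective. Let $q'\colon\mathcal Y\times_{\mathcal Z}\mathcal P\to\mathcal Y$ be the base change of $q$, let $\mathrm{pr}$ be the projection to $\mathcal P$, and let $\delta$ be the diagonal section of $q'$. The cycle class of $\delta$ is a map $\mathrm{cl}\colon\delta_*\F_p\to\F_p[2d]$ of trace one. Since $\mathrm{pr}\circ\delta$ lands in $\mathcal Y$, we have $\delta_*\F_p\otimes\mathrm{pr}^*j_!\FF^\vee=\delta_*\FF^\vee$. Tensor $\mathrm{cl}$ with $\mathrm{pr}^*j_!\FF^\vee$ and apply $Rq'_*$. As pushforward on v-sites commutes with base change, this gives a map
\[\gamma\colon\FF^\vee\to g^*Rq_*j_!\FF^\vee[2d].\]
The composite $g^*\theta(y)\circ\gamma$ is $\mathrm{tr}\circ Rq'_*(\mathrm{cl}\otimes\mathrm{pr}^*\tilde y)$. Factoring the tensor product in the other order shows that this is $\mathrm{tr}(\mathrm{cl})\cdot y=y$. The claim follows.

Let $M=R\Gamma(\PP,j_!\FF^\vee)$, a complex of discrete $K'$-modules over $\OO_C/p$. By \eqref{kunneth}, applied to each term of \eqref{orlik}, the complex $Rq_*j_!\FF^\vee$ is $M\otimes_{\OO_C/p}\Ob$. So $\theta$ takes values in $\Ext^{s-2d}_{K'}(M,\OO_C/p)$. The group $K'$ is a Poincar\'e duality group of dimension $n^2$ \cite[V.2.5.8]{Laz}, and $\OO_C/p$ is almost self-injective. Hence this Ext group is the one in the statement.
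\end{proof}

\begin{cor}\label{bundles}
For all $V\in\mathcal A$ and $s\ge0$, we have $\dim H^s(S;V_t)=O(\ell(t)^d)$.
\end{cor}

\begin{proof}
By Corollary \ref{compact}, Lemma \ref{duality} and Lemma \ref{rank}(b), the families $H^s(\mathcal Y,\bar\omega^t\wt f)$ are small for all $s$ and all $f\in\Phi$. By Lemma \ref{devissage}, so are the families $H^s(\mathcal Y,V_t\otimes\Ob)$. The map $\mathcal Y\to\XX$ is a torsor for the finite group $K/K'$, so the same holds on $\XX$. Now apply Theorem \ref{compare}.
\end{proof}

\begin{remark}
The corollary fails for general open subgroups of $S$. For $n\ge2$, the Sylow $p$-subgroup fixes the class $(u_1\cdots u_d)^{-1}\in H^d_\mm(\bar A)$, and hence all of its Frobenius powers. By local duality and Poincar\'e duality, $H^{n^2}(G;\Omega^d)$ is then infinite for every torsion-free open pro-$p$ subgroup $G\subset S$. The proof above depends on the fact that our coefficients extend from $\mathcal D$ to $\PP$.
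\end{remark}

\section{The homotopy groups of $E_n^{hG_n}$}\label{LT}

We can now prove the results stated in the introduction. We recall that $H^*(S;M)=H^*(G_n;M)\otimes\F$ when $M$ is an $\F$-module with a semilinear $G_n$-action.

\subsection{Upper bounds}

\begin{proof}[Proof of Theorem \ref{cohom}]
The groups vanish when $t$ is odd. Since $\det$ has finite order modulo $p$, the first bound follows from \eqref{KS} and Corollary \ref{bundles}, with $V$ a tensor power of $\Omega^d$.

For the second, put $N_t=\pi_{2t}E_n/(p,u_1^\infty,\dots,u_d^\infty)=H^d_\mm(\bar\omega^t)$. By local duality, its Pontryagin dual is $\bar\omega^{-t}\otimes\Omega^d$. So Corollary \ref{bundles} gives $\dim H_a(S;N_t)=O(\ell(t)^d)$ for every $a$. We must pass from homology to cohomology, although $S$ may have $p$-torsion.

Let $P$ be the normal Sylow $p$-subgroup of $S$. The algebra $H^*(P;\F_p)$ is finitely generated and has Krull dimension at most one \cite[Theorem 6.2.10]{Rav}. It is finite over its ring of $S/P$-invariants, which is $H^*(S;\F_p)$. So there is a class $x\in H^q(S;\F_p)$, with $q>0$, that acts on $H^*(P;\F_p)$ with finite kernel and cokernel. The fiber $\mathcal K$ of $x\colon\F_p\to\F_p[q]$ is then perfect over the Noetherian local ring $\F_p[[P]]$, and hence over $\F_p[[S]]$. Thus
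\[R\Hom_S(\mathcal K,N_t)\simeq R\Hom_S(\mathcal K,\F_p[[S]])\otimes^L_{\F_p[[S]]}N_t.\]

By \cite[V.2.5.8]{Laz}, $R\Hom_S(\F_p,\F_p[[S]])\simeq\F_p[-n^2]$; the action is trivial because the adjoint representation has determinant one. So each cohomology group of the right side is bounded by two homology groups of $N_t$. It follows that the cokernel of $x\colon H^{s-q}(S;N_t)\to H^s(S;N_t)$ has dimension $O(\ell(t)^d)$. Induction on $s$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Y$ be either $L_{K(n)}\Sph$ or the Brown--Comenetz dual $I_n$ of $M_n\Sph=\mathrm{fib}(L_n\Sph\to L_{n-1}\Sph)$. By Gross--Hopkins duality \cite{HG,Str}, $I_n$ is $K(n)$-locally invertible, and its Morava module is a shift of $\pi_*E_n$ twisted by the determinant. So in both cases, Theorem \ref{cohom} applies to the $E_2$-term of the descent spectral sequence for $\pi_*(Y/p)$.

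By the theorem of Hopkins and Ravenel, this spectral sequence converges strongly and has a horizontal vanishing line on a finite page (see \cite[\S6]{HS} and \cite{DH}). Hence $\pi_t(Y/p)$ has length $O(\ell(t)^d)$.

The group $\pi_tL_{K(n)}\Sph$ is derived $p$-complete, and its reduction modulo $p$ injects into $\pi_t(L_{K(n)}\Sph/p)$. This gives the first assertion.

Dualizing the case $Y=I_n$ shows that $\pi_t(M_n\Sph/p)$ has length $O(\ell(t)^d)$. By induction on $n$, so does $\pi_t(L_n\Sph/p)$. For $t\ne0$, the group $\pi_tL_n\Sph$ is $p$-power torsion, and its subgroup of elements killed by $p$ is a quotient of $\pi_{t+1}(L_n\Sph/p)$. This gives the second assertion.
\end{proof}

\subsection{Lower bounds}
Fix an integer $c\ge0$. For a monomial
\[v_n^a/(v_1^{j_1}\cdots v_d^{j_d}),\qquad j_i\ge1,\]
put $k_0=0$ and $k_i=\lceil\log_pj_i\rceil$. Call the monomial \emph{$c$-admissible} if $p^{k_{i-1}+c}$ divides $j_i$ for all $i$, and $p^{k_d+c}$ divides $a$.

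In this case $k_1\le\dots\le k_d$. Since $v_i^{p^k}$ is invariant modulo $(p,v_1^{p^k},\dots,v_{i-1}^{p^k})$, the ideals
\[J_i=(p,v_1^{j_1},\dots,v_{i-1}^{j_{i-1}})\]
are invariant, and the monomial is primitive in $v_n^{-1}BP_*/(p,v_1^\infty,\dots,v_d^\infty)$.

\begin{lemma}\label{count}
The number of $c$-admissible monomials with $a>0$ and degree in $[T/3,2T/3]$ is $\gg T(\log T)^d$.
\end{lemma}

\begin{proof}
There are $\gg(\log T)^d$ sequences with $k_i-k_{i-1}>c$ and $p^{k_d}\le\sqrt T$. For each of them, there are $(1-1/p)p^{k_i-k_{i-1}-c}$ choices of $j_i$, and then $\gg Tp^{-k_d}$ choices of $a$. The product of these numbers is $\gg T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Only the lower bounds remain to be proved. It suffices to prove them for the lengths of the mod $p$ homotopy groups.

We first consider $L_n\Sph$. There is an integer $r_0$ such that the $E(n)$-based Adams spectral sequence of any spectrum has $E_{r_0}=E_\infty$ and converges to the homotopy of the $E(n)$-localization \cite[\S6]{HS}. Put $c=2^n(r_0+1)$, and fix a $c$-admissible monomial. Starting from $Y_1=L_n\Sph/p$, we construct spectra $Y_i$, built from $2^i$ local cells, with $E(n)_*Y_i=E(n)_*/J_i$.

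Suppose that $Y_i$ is given. The cell filtration shows that the comodule algebra $E(n)_*(DY_i\wedge Y_i)$ is killed by $J_i^{2^i}$. Since $p\in J_i$, the $p$th power map carries congruences modulo $J_i^m$ to congruences modulo $J_i^{m+1}$. So the element $x=v_i^{p^k}\cdot1$ of this algebra is primitive for $k=k_{i-1}+2^i$, and it is central. The $E_2$-term for $DY_i\wedge Y_i$ is killed by $p^{2^i}$. By the Leibniz rule, the $p^{2^ir_0}$th power of $x$ is a permanent cycle. Thus $Y_i$ has a self-map inducing $v_i^{j_i}$ if $i<n$, and $v_n^a$ if $i=n$. For $i<n$, let $Y_{i+1}$ be its cofiber.

We have $Y_n=M_nY_n$. Compose the inclusion of the bottom cell of $Y_n$ with this self-map, and then with the boundary maps $M_nY_{i+1}\to M_nY_i$ (omitting suspensions). This gives an element of $\pi_*(M_n\Sph/p)$. On homology, each boundary map is the inclusion of the $v_i^{j_i}$-torsion. So the Hurewicz image of our element in
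\[E(n)_*(M_n\Sph/p)=\Sigma^{-d}E(n)_*/(p,v_1^\infty,\dots,v_d^\infty)\]
generates the submodule killed by $J_n$. It is therefore a nonzero multiple of the given monomial plus terms with smaller denominators. These images are linearly independent as the monomial varies.

By Lemma \ref{count}, the groups $\pi_t(M_n\Sph/p)$ with $0<t\le T$ have total length $\gg T(\log T)^d$. By Theorem \ref{main}, the corresponding total for $L_{n-1}\Sph/p$ is $O(T(\log T)^{d-1})$ when $n\ge2$, and it is zero when $n=1$. The lower bound for $L_n\Sph$ follows.

Now let $p$ be odd, with $2p-2>n^2$. Then $p-1$ does not divide $n$, so $S$ is a Poincar\'e duality group of dimension $n^2$. The descent spectral sequence for $L_{K(n)}\Sph/p$ collapses by sparseness. By \eqref{KS}, the group $H^{n^2}(S;\bar\omega^t)$ is dual to
\[H^0\bigl(S;N_{n-t}\otimes{\det}^{\pm1}\bigr).\]
Let $u$ generate $\omega$, and let $\chi\colon S\to\F^\times$ be the surjective character by which $S$ acts on $\bar\omega/\mm$. Modulo $J_n$, the element $u^{bp^{k_d}}$ is an eigenvector for $\chi^{bp^{k_d}}$. Modulo $p$, the character $\det$ is a power of $\chi$. So if $b$ lies in a suitable residue class modulo $p^n-1$, then $u^{bp^{k_d}}/(v_1^{j_1}\cdots v_d^{j_d})$ defines an invariant of the twisted module. The count in Lemma \ref{count}, made with $b$ negative, gives the required bound.
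\end{proof}

\begin{proof}[Proof of Theorem \ref{anss}]
Write $\Ext^{s,t}(M)$ for $\Ext^{s,t}_{BP_*BP}(BP_*,M)$. The chromatic spectral sequence of \cite{MRW} for $BP_*/p$ has the form
\[E_1^{r,a}=\Ext^{a,t}\bigl(v_{r+1}^{-1}BP_*/(p,v_1^\infty,\dots,v_r^\infty)\bigr)\Longrightarrow\Ext^{r+a,t}(BP_*/p).\]
By Morava's change of rings theorem and Theorem \ref{cohom} at height $r+1$, we have $\dim E_1^{r,a}=O(\ell(t)^r)$. Hence $\dim\Ext^{s-1,t}(BP_*/p)=O(\ell(t)^{s-1})$. For $t>0$ the groups $\Ext^{s,t}(BP_*)$ are finite, so
\begin{equation}\label{bock}
\dim\Ext^{s-1,t}(BP_*/p)=\rank\Ext^{s-1,t}(BP_*)+\rank\Ext^{s,t}(BP_*).
\end{equation}
This proves the upper bound.

For the lower bound, take $n=s$. The $0$-admissible monomials with $a>0$ are linearly independent in $E_1^{s-1,0}$. They are permanent cycles, because they lie in $BP_*/(p,v_1^\infty,\dots,v_{s-1}^\infty)$. If $s\ge2$, then in degree $t$ the sources of the differentials that could hit them have dimension $O(\ell(t)^{s-2})$, and so does the first term on the right of \eqref{bock}. If $s=1$, both of these vanish. The lower bound now follows from Lemma \ref{count}.
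\end{proof}

\end{document}
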